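\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\val}{\operatorname{val}}
\newcommand{\lex}{<_{\mathrm{lex}}}
\newcommand{\Cl}[1]{\mathcal{#1}}

\begin{document}

\title[One quantifier alternation on trees]{Separating regular tree
  languages with one quantifier alternation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that it is decidable whether a regular language of finite
  unranked trees can be defined by a first-order sentence with prefix
  $\exists^*\forall^*$, and whether two such languages can be separated
  by such a sentence. This solves a problem of Boja\'nczyk and Segoufin.
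  We also refute the characterization that they conjectured. Closures
  are computed by means of a padded $\omega$-power, which has to be
  applied to all branches of a tree at once.
\end{abstract}

\keywords{Regular tree language, quantifier alternation, separation,
  forest algebra, closure, omega-power}

\subjclass[2020]{Primary: 68Q70; Secondary: 03B25, 03D05, 20M35}

\maketitle

\section{Introduction}
\label{sec:intro}

One of the achievements of algebraic language theory is that logical
properties of a regular language can often be read off a finite algebra.
The quantifier alternation hierarchy of first-order logic is a standard
test for this method. For words, its level $\Sigma_2$, given by the
sentences with prefix $\exists^*\forall^*$, is well understood. Arfi
\cite{Arfi} proved that it has decidable membership. Pin and Weil
\cite{PW} characterized it by the requirement that $v^\omega$ may be
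replaced by $v^\omega wv^\omega$ whenever all letters of $w$ occur
in~$v$. Place and Zeitoun \cite{PZ} solved the more general separation
problem, which asks whether some language of the class contains one
given regular language and avoids another.

Much less is known for trees. Boolean combinations of existential
sentences were characterized by Boja\'nczyk, Segoufin and Straubing
\cite{BSS}, and Goubault-Larrecq and Schmitz \cite{GS} solved the
corresponding separation problem. Boja\'nczyk and Segoufin \cite{BS}
treated the class $\Delta_2$ of the languages that belong to $\Sigma_2$
together with their complements. In the presence of the ancestor and
lexicographic orders, it is characterized by the identity
$v^\omega=v^\omega wv^\omega$, where the context $w$ is obtained from
the context $v$ by deleting nodes. They asked for an effective
characterization of $\Sigma_2$ itself, and conjectured that, as for
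words, one only has to weaken the identity to an implication. To our
knowledge, both the problem and the conjecture have remained open.

Our approach comes from the work of Almeida, Costa and Zeitoun
\cite{ACZ} on $\Cl R$-trivial semigroups. They decide separation by
describing the closure of a regular language within a finite structure.
Its elements record behaviors of an automaton, and its $\omega$-power is
not the natural one: the natural power is padded with the relation
$\varepsilon(B)$ of reachability by words over the set $B$ of letters
being repeated. The padding accounts for what the separating languages
cannot see, and every behavior that it adds is realized by an actual
term.

We carry this idea over to trees. Padding the powers of contexts turns
out not to be enough. Indeed, we exhibit a language over a one-letter
alphabet that satisfies the condition of Boja\'nczyk and Segoufin but is
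not in $\Sigma_2$ (Proposition~\ref{p:counterexample}). The remedy is to
iterate families of terms with many holes, and to insert
$\varepsilon(B)$ across all branches simultaneously. Our main result
(Theorem~\ref{t:main}) rests on the fact that this operation, used in a
nested fashion, accounts for every failure of separation. It follows
that definability, separation and covering are decidable for $\Sigma_2$
on finite trees. Definability is decidable in both signatures considered
in~\cite{BS}, and separating sentences can be computed.

Some earlier ingredients should be pointed out. The description of
$\exists^k\forall^*$ sentences by preservation under the substructures
that contain $k$ chosen elements is due to Sankaran, Adsul and
Chakraborty \cite{SAC,San}, and Section~\ref{sec:closures} adapts it to
separation. It deals with one value of $k$ at a time, whereas our task
is to bound~$k$. For words, a two-sided padded power already appears in
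the algorithm of~\cite{PZ}. Finally, once the question has been turned
into a boundedness problem, its decidability can also be derived from
the theory of cost functions of Colcombet and L\"oding \cite{CL}. Our
direct proof gives an explicit bound and shows how the obstructions are
built. We use \cite{CL} only for the last corollary, which adds closest
common ancestors to the signature.

After fixing notation in Section~\ref{sec:prelim}, we describe the
relevant closures in Section~\ref{sec:closures} and give the
counterexample in Section~\ref{sec:counterexample}. A finite model for
the deletion of nodes is set up in Section~\ref{sec:model}, and the
padded power is studied in Section~\ref{sec:power}.
Section~\ref{sec:recognition} contains the main theorem and its
algorithmic consequences.

\section{Preliminaries}
\label{sec:prelim}

We follow the terminology of \cite{BW,BS}. A \emph{forest} over a finite
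alphabet $A$ is a finite sequence of finite $A$-labeled trees, in which
each node has an arbitrary number of ordered children. We write $0$ for
the empty forest, $s+t$ for concatenation, and $as$ for the tree obtained
by placing a root labeled $a$ above the forest~$s$. A \emph{language} is
a set of nonempty forests. A \emph{context} is a forest with one extra
unlabeled leaf, called the hole. Substitution for the hole is denoted by
juxtaposition.

A forest is regarded as a relational structure on its set of nodes, with
a unary predicate for each letter, the strict ancestor order $<$, and the
lexicographic (depth-first) order $\lex$. The substructure of a forest
$s$ induced by a set $Y$ of nodes is again a forest, called a
\emph{piece} of~$s$. Thus, when a node is deleted, its children take its
place. Pieces of contexts are defined in the same way, but must retain
the hole.

The class $\Sigma_2$ consists of the languages defined by sentences of
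the form
$\exists x_1\cdots\exists x_M\,\forall y_1\cdots\forall y_p\,\varphi$,
with $\varphi$ quantifier-free. We write $\Sigma_2(<)$ for the subclass
obtained by forbidding~$\lex$. Its members are \emph{commutative}, that
is, closed under reordering siblings and reordering roots. A language
\emph{separates} $L$ from $K$ if it contains $L$ and is disjoint
from~$K$.

A \emph{recognizer} is a finite monoid $(H,+,0)$, not necessarily
commutative, together with a map $h\mapsto ah$ from $H$ to itself for
each $a\in A$. It determines a function $\alpha$ from forests to $H$ by
\[
  \alpha(0)=0,\qquad \alpha(s+t)=\alpha(s)+\alpha(t),\qquad
  \alpha(as)=a\alpha(s).
\]
We call $\alpha(s)$ the \emph{value} of~$s$. A language is
\emph{regular} if it is of the form $\alpha^{-1}(F)$ for some recognizer
and some $F\subseteq H$. Regularity is effectively equivalent to
definability in monadic second-order logic, and emptiness of regular
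languages is decidable. Finitely many regular languages always admit a
common recognizer.

\section{Closures of regular languages}
\label{sec:closures}

For a language $K$ and an integer $M\ge1$, let $K^{[M]}$ be the language
of all nonempty forests $s$ such that every set of at most $M$ nodes of
$s$ is contained in a piece of $s$ that belongs to~$K$. These languages
contain $K$ and decrease as $M$ grows. To see that they are closures, we
need a pumping argument.

\begin{Lemma}
  \label{l:small}
  Let $X$ be a set of at most $M$ nodes of a forest $s$, and let
  $c=|H|(M+1)$. Then $s$ has a piece with at most $c^{c+1}$ nodes that
  contains $X$ and has value $\alpha(s)$.
\end{Lemma}

\begin{proof}
  Apply the following two operations for as long as possible. If the
  subtrees rooted at a node and at one of its proper descendants have the
  same value and contain equally many nodes of $X$, delete the nodes of
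  the former that are not in the latter. If two distinct nonempty
  suffixes of a list of sibling trees, or of the list of all trees of the
  forest, have the same value and contain equally many nodes of $X$,
  delete the trees that belong only to the longer one. Both operations
  preserve $X$ and the value of the forest. At the end, all branches and
  all lists have length at most~$c$.
\end{proof}

\begin{Prop}
  \label{p:closure}
  If $K$ is regular, then $K^{[M]}$ is the least language containing $K$
  that is defined by a sentence of the form
  $\forall x_1\cdots\forall x_M\,\exists y_1\cdots\exists y_p\,\varphi$,
  with $p$ arbitrary and $\varphi$ quantifier-free. Such a sentence can
  be computed, and it can be chosen without $\lex$ if $K$ is commutative.
\end{Prop}

\begin{proof}
  Take a recognizer for $K$ and let $p=c^{c+1}$, with $c$ as in
  Lemma~\ref{l:small}. The atomic type of a tuple of nodes determines the
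  piece that it induces. Hence there is a computable quantifier-free
  formula $\varphi$ stating that the piece induced by
  $x_1,\ldots,x_M,y_1,\ldots,y_p$ belongs to~$K$. If $K$ is commutative,
  this condition does not depend on~$\lex$. By Lemma~\ref{l:small}, the
  resulting sentence defines $K^{[M]}$.

  Now suppose that a sentence
  $\forall x_1\cdots\forall x_M\,\exists\bar y\,\psi$, with $\psi$
  quantifier-free, holds throughout $K$, and let $s\in K^{[M]}$. Any
  choice of $x_1,\ldots,x_M$ in $s$ lies in a piece belonging to~$K$.
  This piece contains witnesses for $\bar y$, which are also witnesses
  in~$s$. Thus $s$ satisfies the sentence.
\end{proof}

Taking complements, we see that $L$ is separated from a regular language
$K$ by a member of $\Sigma_2$ if and only if
\begin{equation}
  \label{eq:separation}
  L\cap K^{[M]}=\emptyset\quad\text{for some }M\ge1.
\end{equation}
If $K$ is commutative, the same condition characterizes separation by a
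member of~$\Sigma_2(<)$.

\section{Powers of contexts do not suffice}
\label{sec:counterexample}

The conjecture of \cite{BS} is that a regular language $L$ belongs to
$\Sigma_2$ exactly when
\begin{equation}
  \label{eq:conjecture}
  p\,v^\omega t\in L\implies p\,v^\omega w\,v^\omega t\in L
\end{equation}
for all forests $t$ and all contexts $p,v,w$ such that $w$ is a piece
of~$v$. Here, $v^\omega$ stands for a power of $v$ that is idempotent in
the syntactic forest algebra of~$L$.

Consider forests over a one-letter alphabet. Call a node a \emph{defect}
if its number of children is neither $0$ nor~$2$, and call it
\emph{sound} if the subtree rooted at it contains no defect. A node is
\emph{split} if it has exactly two children and exactly one of them is
sound. Let $L_0$ consist of the trees without defects and of the forests
with a split node. This language is commutative and first-order
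definable.

\begin{Prop}
  \label{p:counterexample}
  The language $L_0$ satisfies \eqref{eq:conjecture} but does not belong
  to~$\Sigma_2$.
\end{Prop}

\begin{proof}
  Consider the complete binary tree with levels $0,\ldots,M+2$, which
  belongs to~$L_0$. Given at most $M$ of its nodes, choose a level
  $\ell\in\{1,\ldots,M+1\}$ that contains none of them, and delete that
  level. The nodes of level $\ell-1$ now have four children, the nodes
  above them have two unsound children, and all other nodes are sound. So
  this piece is not in~$L_0$. By \eqref{eq:separation}, applied to $L_0$
  and its complement, $L_0$ is not in~$\Sigma_2$.

  For \eqref{eq:conjecture}, it suffices to show that
  $s=p\,v^{2n}t\in L_0$ implies $s'=p\,v^nw\,v^nt\in L_0$ whenever
  $n\ge3$. We regard the nodes of $s$ as nodes of~$s'$, and we may assume
  that $v$ has a node besides its hole.

  \smallskip
  \emph{Case 1: the hole of $v$ is a root.} Then so is the hole of $w$,
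  and $s'$ is obtained by inserting trees in a list of at least $2n$
  siblings or roots. In particular, $s$ is not a tree without defects, so
  it has a split node~$x$. The parent of the list, if any, is a defect of
  both forests. Hence the same nodes of $s$ are sound in $s$ and in $s'$,
  and $x$ is split in~$s'$.

  \smallskip
  In the remaining cases, the hole of $v$ has a parent. Number the copies
  of $v$ in $s$ as $v_1,\ldots,v_{2n}$, from the top. Let $y_i$ be the
  parent of the hole of $v_i$, and let $r_i$ be the root of the tree of
  $v_i$ that contains the hole. For $i<2n$, the children of $y_i$ in $s$
  are $r_{i+1}$ and the roots of a family of \emph{side trees}, whose
  shapes do not depend on~$i$. Corresponding nodes of
  $v_1,\ldots,v_{2n-1}$ have equally many children in~$s$. In passing to
  $s'$, only $y_n$ can change its children, and only $y_n$ and its
  ancestors can change their subtrees.

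  \smallskip
  \emph{Case 2: $v^{2n}t$ has a defect.} Since $n+2\le2n-1$, there is one
  in $v_{n+2}\cdots v_{2n}t$. Therefore $r_{n+1}$ and its ancestors are
  unsound in both forests, and the same nodes of $s$ are sound in $s$ and
  in~$s'$. The forest $s$ has a split node~$x$. If $x\ne y_n$, then $x$
  is split in~$s'$. If $x=y_n$, then there is exactly one side tree and
  it has no defects, so $y_{n-1}$ is split in~$s'$.

  \smallskip
  \emph{Case 3: $v^{2n}t$ has no defect.} Then there is exactly one side
  tree and it has no defects. If $y_n$ is unsound in $s'$, then so is
  $r_n$, and $y_{n-1}$ is split in~$s'$. Otherwise, $y_n$ is sound in
  both forests, which therefore have the same roots, the same defects and
  the same split nodes. Again, $s'\in L_0$.
\end{proof}

Thus, $L_0$ tolerates the alteration of any one long branch, but not the
alteration of all branches at once.

\section{A finite model for pieces}
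\label{sec:model}

We now describe the values of the pieces that contain a given set of
nodes. The description is kept abstract because the main induction will
change the model. A binary relation $R$ on a set $Q$ is identified with
the map that sends $S\subseteq Q$ to its image~$RS$.

\begin{Def}
  \label{def:system}
  A \emph{system} $\Cl G$ consists of a nonempty finite set $Q$ of
  \emph{states}, a finite set $\Theta$ of \emph{sorts}, and a finite set
  of \emph{gates}. Each sort $\kappa$ comes with a set
  $D_\kappa\subseteq Q$ and a reflexive relation $R_\kappa$ on~$Q$. Each
  gate comes with an output sort $\kappa$, two input sorts
  $\kappa_1,\kappa_2$, and two monotone maps
  $f,\bar f:\Cl P(Q)^2\to\Cl P(Q)$. We require
  $f(S,S')\subseteq\bar f(S,S')$ and
  \begin{equation}
    \label{eq:gate}
    \bar f(D_{\kappa_1},D_{\kappa_2})=D_\kappa,\quad
    \bar f(S,D_{\kappa_2})=R_{\kappa_1}S,\quad
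    \bar f(D_{\kappa_1},S)=R_{\kappa_2}S
  \end{equation}
  for all $S,S'\subseteq Q$. A \emph{constant} of sort $\kappa$ is a pair
  $(\kappa,S)$ with $S\subseteq D_\kappa$. A \emph{term} is a finite
  binary tree with constants at the leaves and gates at the inner nodes,
  such that the children of each inner node have the prescribed input
  sorts.
\end{Def}

We write $s_y$ for the subterm of $s$ at a node $y$, and $\kappa_y$ for
its sort. Given a set $X$ of nodes of $s$, which we call \emph{marked},
define $\val(s,X)\subseteq Q$ from the leaves upward. A leaf
$(\kappa,S)$ yields $S$ if it is marked, and $D_\kappa$ otherwise. An
inner node applies $f$ to the results of its children if it is marked,
and $\bar f$ otherwise. The set $\val(s,X)$ decreases as $X$ grows, and
$\val(s,\emptyset)=D_\kappa$ if $s$ has sort~$\kappa$. In
$\val(s_y,X)$, the marks outside $s_y$ are ignored. For $m\ge1$, put
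\[
  T_m(s)=\bigcap_{|X|\le m}\val(s,X).
\]
These sets decrease as $m$ grows.

A recognizer $H$ gives rise to the following system $\Cl G_H$. Its states
are the elements of~$H$. Its sorts are the triples $\kappa=(h,D,R)$ with
$h\in H$, $0\in D\subseteq H$ and $R$ reflexive; here $D_\kappa=D$ and
$R_\kappa=R$. There is a gate for each letter $a$ and each choice of
sorts $\kappa,\kappa_1,\kappa_2$ such that their first components satisfy
$h=ah_1+h_2$ and such that \eqref{eq:gate} holds for
\[
  f(S,S')=aS+S',\qquad \bar f(S,S')=(aS+S')\cup(S+S').
\]
Let $\Lambda_H$ be the set of constants $((0,\{0\},R),\{0\})$.

A nonempty forest has a unique expression as $as_1+s_2$. We encode it by
a gate for $a$ placed above the encodings of $s_1$ and $s_2$, and we
encode the empty forest by a leaf from~$\Lambda_H$. The components $h$
and $D$ of the sorts are then determined from the leaves upward. The
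components $R$ are determined by \eqref{eq:gate}, except at the root,
where $R$ is arbitrary. They are reflexive because $0$ belongs to
every~$D$. Conversely, every term with leaves in $\Lambda_H$ encodes a
forest, whose value is the first component of the sort of the term. The
inner nodes of the term correspond to the nodes of the forest, and marks
on leaves have no effect. An immediate induction gives
\begin{equation}
  \label{eq:pieces}
  \val(s,X)=\{\alpha(t): t\text{ is a piece of $s$ containing }X\}.
\end{equation}

We return to an arbitrary system, with $n=|Q|$. To \emph{cut} a term $s$
at a set $Y$ of pairwise incomparable nodes is to replace each $s_y$,
$y\in Y$, by some constant $(\kappa_y,S_y)$.

\begin{Lemma}
  \label{l:basic}
  Let $s$ be a term, let $t$ be obtained by cutting $s$ at $Y$, and let
  $m\ge1$.
  \begin{enumerate}[label=$(\roman*)$,leftmargin=*]
  \item\label{i:exact} There is $X$ with $|X|\le nm$ and
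    $\val(s,X)\subseteq T_m(s)$.
  \item\label{i:lower} If $|X|\le m$ and $S_y\subseteq\val(s_y,X)$ for
    all $y\in Y$, then $T_m(t)\subseteq\val(s,X)$. In particular, if
    $S_y\subseteq T_m(s_y)$ for all $y\in Y$, then
    $T_m(t)\subseteq T_m(s)$.
  \item\label{i:upper} If $T_m(s_y)\subseteq S_y$ for all $y\in Y$, then
    $T_{nm^2}(s)\subseteq T_m(t)$.
  \item\label{i:path} If all nodes of $X$ lie in $s_y$, and
    $\kappa_1,\ldots,\kappa_p$ are the sorts of the nodes on the path
    from the root (excluded) to $y$ (included), then
    \[
      \val(s,X)=R_{\kappa_1}\cdots R_{\kappa_p}\val(s_y,X).
    \]
  \end{enumerate}
\end{Lemma}

\begin{proof}
  For \ref{i:exact}, choose for each state outside $T_m(s)$ a set of at
  most $m$ marks that excludes it, and take the union of these sets.

  For \ref{i:lower}, mark in $t$ the nodes of $X$ that lie in no $s_y$,
  as well as those $y\in Y$ for which $s_y$ meets~$X$. This gives a set
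  $X'$ with $|X'|\le m$. Each $y\in Y$ yields in $t$ a subset of what it
  yields in $s$, so $\val(t,X')\subseteq\val(s,X)$.

  For \ref{i:upper}, let $X'$ be a set of at most $m$ nodes of~$t$.
  Replace each $y\in X'\cap Y$ by the set of at most $nm$ nodes of $s_y$
  given by~\ref{i:exact}. The resulting set $X$ has at most $nm^2$ nodes,
  and $\val(s,X)\subseteq\val(t,X')$.

  Finally, \ref{i:path} follows from~\eqref{eq:gate}.
\end{proof}

\section{A padded \texorpdfstring{$\omega$}{w}-power for trees}
\label{sec:power}

Fix a system $\Cl G$ with $n$ states, a set $B$ of sorts and a set
$\Lambda$ of constants. In analogy with \cite{ACZ}, let $\varepsilon(B)$
be the reflexive and transitive closure of $\bigcup_{b\in B}R_b$.

\begin{Def}
  A \emph{$(B,\Lambda)$-term} is a term whose root is an inner node,
  whose other inner nodes have sorts in $B$, and whose leaves carry
  constants from~$\Lambda$. A constant $(\kappa,S)$ is
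  \emph{$(B,\Lambda)$-attainable} if, for every $M\ge1$, there is a
  $(B,\Lambda)$-term $s$ of sort $\kappa$ with $S\subseteq T_M(s)$.
\end{Def}

We omit the prefix $(B,\Lambda)$ when it refers to the pair just fixed.
Note that attainability is preserved when $S$ is replaced by a subset.
Let $\Lambda^*$ consist of $\Lambda$ and of the attainable constants
whose sort belongs to~$B$.

\begin{Lemma}
  \label{l:substitution}
  Every $(B,\Lambda^*)$-attainable constant is attainable.
\end{Lemma}

\begin{proof}
  Given $M$ and a $(B,\Lambda^*)$-term $t$, replace each leaf
  $(\kappa,S)\notin\Lambda$ by a $(B,\Lambda)$-term $u$ of sort $\kappa$
  with $S\subseteq T_M(u)$. Since these sorts belong to $B$, the result
  is a $(B,\Lambda)$-term~$s$. Lemma~\ref{l:basic}\ref{i:lower} gives
  $T_M(t)\subseteq T_M(s)$.
\end{proof}

The operation that we are about to define follows two sets of states
through an iteration: a set $U$ that is already attainable, and a set $V$
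that we wish to attain. If each round of the iteration preserves both,
and $V\subseteq\varepsilon(B)U$, then one can use $V$ near the root and
$U$ near the leaves, passing from one to the other in a band without
marks. Informally, if $E$ is the effect of one round, the natural power
$E^\omega$ gives way to $E^\omega\varepsilon(B)E^\omega$.

To follow two sets at once, we use the \emph{doubled} system $\Cl G^2$.
It has state set $Q\times\{1,2\}$, whose subsets are identified with
pairs of subsets of~$Q$. Its sorts and gates are those of $\Cl G$, with
all the data taken componentwise. Its constants are thus triples
$(\kappa,U,V)$. A term $t$ of $\Cl G^2$ amounts to two terms $t^1,t^2$ of
$\Cl G$ that differ only in the sets carried by their leaves, and
$T_m(t)=(T_m(t^1),T_m(t^2))$.

Suppose that $r=|B|\ge1$, write
$B=\{b_j:j\in\mathbb Z/r\mathbb Z\}$, and fix a set $Z\subseteq Q$.

\begin{Def}
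  \label{def:Phi}
  A \emph{configuration} is a quadruple $(j,\kappa,U,V)$, with
  $j\in\mathbb Z/r\mathbb Z$, $\kappa\in\Theta$ and
  $U,V\subseteq D_\kappa$, such that $(\kappa,U)$ is attainable and
  \[
    V\subseteq Z\subseteq\varepsilon(B)U.
  \]
  For a set $\Gamma$ of configurations, let
  \[
    \Lambda_j(\Gamma)=\{(\kappa,S,S):(\kappa,S)\in\Lambda^*\}
    \cup\{(b_j,U,V):(j+1,b_j,U,V)\in\Gamma\}.
  \]
  Let $\Phi(\Gamma)$ be the set of configurations $(j,\kappa,U,V)$ such
  that the constant $(\kappa,U,V)$ is
  $(B\setminus\{b_j\},\Lambda_j(\Gamma))$-attainable in~$\Cl G^2$.
\end{Def}

The operator $\Phi$ is clearly monotone. The next result says that the
states added by the padding are realized by actual terms.

\begin{Prop}
  \label{p:power}
  If $\Gamma\subseteq\Phi(\Gamma)$ and
  $(j_0,\kappa_0,U_0,V_0)\in\Gamma$, then $(\kappa_0,V_0)$ is attainable.
\end{Prop}

\begin{proof}
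  Fix $M\ge1$. For each $c=(j,\kappa,U,V)\in\Gamma$, choose a
  $(B\setminus\{b_j\},\Lambda_j(\Gamma))$-term $t_c$ of $\Cl G^2$, of
  sort $\kappa$, such that
  \begin{equation}
    \label{eq:layer}
    U\subseteq T_M(t_c^1)\quad\text{and}\quad V\subseteq T_M(t_c^2).
  \end{equation}
  A leaf of $t_c$ is called a \emph{hole} if its label $(b_j,U',V')$
  comes from a configuration $c'=(j+1,b_j,U',V')\in\Gamma$. We then say
  that $c'$ is the configuration of the hole. Every other leaf has a
  label $(\kappa',S,S)$ with $(\kappa',S)\in\Lambda^*$.

  Let $N=(2M+1)rn$. We build a term $u$ of $\Cl G$ in generations.
  Generation~$0$ is a copy of $t_c$ for $c=(j_0,\kappa_0,U_0,V_0)$. For
  $0<g<N$, generation $g$ is obtained by replacing each hole of
  generation $g-1$, with configuration $c'$, by a copy of~$t_{c'}$. The
  remaining holes form generation $N$, and each of their labels
  $(b,U',V')$ is changed to $(b,U')$. Finally, all other leaf labels
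  $(\kappa',S,S)$ are changed to $(\kappa',S)$. Then $u$ is a
  $(B,\Lambda^*)$-term of sort~$\kappa_0$. By
  Lemma~\ref{l:substitution}, it is enough to prove that
  $V_0\subseteq\val(u,X)$ for every set $X$ of at most $M$ nodes.

  Call \emph{junctions} the roots of the copies and the leaves of
  generation~$N$. Each junction $x$ has a configuration, whose last two
  components we denote by $U_x$ and~$V_x$. By \eqref{eq:layer} and
  Lemma~\ref{l:basic}\ref{i:lower}, a junction $x$ of generation $g<N$
  has the following property, for each of the two symbols
  $W\in\{U,V\}$:
  \begin{equation}
    \label{eq:propagate}
    \parbox{.8\textwidth}{if $W_w\subseteq\val(u_w,X)$ for all junctions
      $w$ of generation $g+1$ below $x$, then
      $W_x\subseteq\val(u_x,X)$.}
  \end{equation}
  Starting from generation $N$, we deduce that
  \begin{equation}
    \label{eq:U}
    U_x\subseteq\val(u_x,X)\quad\text{for every junction }x.
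  \end{equation}

  At most $M$ nodes have marks in the subterms of both of their children.
  Hence there are $rn$ consecutive generations $g,\ldots,g+rn-1$, all
  smaller than $N$, that contain no such node and no marked node. Let $x$
  be a junction of generation~$g$. We claim that
  $V_x\subseteq\val(u_x,X)$.

  If $u_x$ has no marks, then $\val(u_x,X)=D_{\kappa_x}$ and there is
  nothing to prove. Otherwise, by the choice of $g$, all marks of $u_x$
  lie in $u_w$ for a single junction $w$ of generation $g+rn$. The sorts
  of the junctions met after $x$ on the path to $w$ run $n$ times through
  $B$, in cyclic order. As all the relations $R_\kappa$ are reflexive,
  their product along this path contains
  $(\bigcup_{b\in B}R_b)^n=\varepsilon(B)$. By
  Lemma~\ref{l:basic}\ref{i:path} and~\eqref{eq:U},
  \[
    \val(u_x,X)\supseteq\varepsilon(B)\val(u_w,X)
    \supseteq\varepsilon(B)U_w\supseteq Z\supseteq V_x.
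  \]
  This proves the claim. Applying \eqref{eq:propagate} with $W=V$ to
  generations $g-1,\ldots,0$, we conclude that $V_0\subseteq\val(u,X)$.
\end{proof}

\section{Recognition of the closures}
\label{sec:recognition}

We now show that whatever survives sufficiently many marks can be
obtained by substitution and padded iteration.

\begin{Prop}
  \label{p:pumping}
  There is a computable function $\mu$ with the following property. For
  every system with $n$ states and $\theta$ sorts, every set $B$ of $r$
  sorts, every set $\Lambda$ of constants and every $(B,\Lambda)$-term
  $s$ of sort $\kappa$, the constant $(\kappa,T_{\mu(n,\theta,r)}(s))$ is
  $(B,\Lambda)$-attainable.
\end{Prop}

\begin{proof}
  We use induction on $r$, for all systems simultaneously, and we ensure
  that $\mu\ge3$. If $r=0$, then $s$ has three nodes, so that
  $T_3(s)\subseteq T_M(s)$ for all $M$, and we set $\mu(n,\theta,0)=3$.

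  Let $r\ge1$ and write $\varepsilon$ for $\varepsilon(B)$. For
  $k=n+1,n,\ldots,0$, we compute from $n,\theta,r$ an integer $m_k$ with
  the following property:
  \begin{equation}
    \label{eq:Pk}
    \parbox{.8\textwidth}{if a $(B,\Lambda)$-term $s$ of sort $\kappa$
      satisfies $|\varepsilon T_{m_k}(s)|\ge k$, then
      $(\kappa,T_{m_k}(s))$ is attainable.}
  \end{equation}
  We may then set $\mu(n,\theta,r)=m_0$. For $k=n+1$ the property is
  vacuous, and we take $m_{n+1}=1$. Assuming that $m=m_{k+1}$ has been
  found, put
  \begin{gather*}
    d=r\theta4^n,\qquad \ell_0=\max\{m,\mu(2n,\theta,r-1)\},\\
    \ell_{i+1}=n\ell_i^2,\qquad m_k=\ell_{2d+2}.
  \end{gather*}
  Let $s$ be a $(B,\Lambda)$-term such that the set
  $Z=\varepsilon T_{m_k}(s)$ has at least $k$ elements. For a node $y$
  of $s$, we abbreviate $T_\ell(s_y)$ to $T_\ell(y)$.

  \smallskip
  \emph{Step 1: two kinds of nodes.} Let $y$ be an inner node. Choose
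  marks in $s_y$ by Lemma~\ref{l:basic}\ref{i:exact} and apply
  Lemma~\ref{l:basic}\ref{i:path}. As the sorts on the path to $y$ belong
  to $B$, we obtain $T_{n\ell}(s)\subseteq\varepsilon T_\ell(y)$ for
  all~$\ell$. Since $m_k\ge n\ell_{2d+1}$, it follows that
  \[
    Z\subseteq\varepsilon T_\ell(y)\subseteq\varepsilon T_m(y)
    \qquad(m\le\ell\le\ell_{2d+1}).
  \]
  Say that $y$ is \emph{easy} if $|\varepsilon T_m(y)|\ge k+1$, and
  \emph{hard} otherwise. If $y$ is easy, then $(\kappa_y,T_m(y))$ is
  attainable, by \eqref{eq:Pk} for $k+1$. If $y$ is hard, then
  \begin{equation}
    \label{eq:hard}
    \varepsilon T_\ell(y)=Z\qquad(m\le\ell\le\ell_{2d+1}).
  \end{equation}

  We shall prove, from the leaves upward, that
  $(\kappa_y,T_{\ell_d}(y))$ is attainable for every inner node~$y$. At
  the root, this yields \eqref{eq:Pk}, because $m_k\ge\ell_d$. Easy nodes
  require no argument. So, let $y$ be hard, and assume the assertion for
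  all inner nodes strictly below~$y$.

  \smallskip
  \emph{Step 2: the constant $(\kappa_x,T_{\ell_{d+1}}(x))$ is attainable
    for every inner node $x$ of $s_y$, including $y$.} Cut $s_x$ at those
  children $w$ of $x$ that are inner nodes, using the constants
  $(\kappa_w,T_{\ell_d}(w))\in\Lambda^*$. This gives a
  $(B,\Lambda^*)$-term $t$ with three nodes. By
  Lemma~\ref{l:basic}\ref{i:upper} and since $\ell_d\ge3$, we have
  \[
    T_{\ell_{d+1}}(x)\subseteq T_{\ell_d}(t)\subseteq T_M(t)
  \]
  for all~$M$. It remains to apply Lemma~\ref{l:substitution}.

  \smallskip
  \emph{Step 3: finding an iteration.} Consider the operator $\Phi$ of
  Definition~\ref{def:Phi}, for the set~$Z$. Let $\Gamma_0$ be the set of
  all configurations, and let $\Gamma_{i+1}=\Phi(\Gamma_i)$. This
  sequence is decreasing and $|\Gamma_0|\le d$, whence
  $\Gamma_d=\Phi(\Gamma_d)$. We claim that
  \begin{equation}
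    \label{eq:claim}
    \bigl(j,\kappa_x,T_{\ell_{d+1+i}}(x),T_{\ell_i}(x)\bigr)\in\Gamma_i
  \end{equation}
  for $0\le i\le d$, every $j$, and every hard node $x$ of~$s_y$. These
  quadruples are configurations, by Step~2 and~\eqref{eq:hard}. This
  settles the case $i=0$, and we proceed by induction on~$i$.

  Let $i\ge1$. Consider the topmost nodes $w$ among the inner nodes of
  sort $b_j$ that lie strictly below~$x$. We form a term $t$ of
  $\Cl G^2$ by cutting $s_x$ at these nodes and labeling the leaves as
  follows:
  \begin{itemize}
  \item a leaf $(\kappa,S)$ of $s$ receives $(\kappa,S,S)$;
  \item an easy node $w$ receives $(b_j,T_m(w),T_m(w))$;
  \item a hard node $w$ receives
    $(b_j,T_{\ell_{d+i}}(w),T_{\ell_{i-1}}(w))$.
  \end{itemize}
  All these labels belong to $\Lambda_j(\Gamma_{i-1})$. For easy nodes
  this follows from Step~1, and for hard nodes from \eqref{eq:claim} for
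  $i-1$ and $j+1$. Hence $t$ is a
  $(B\setminus\{b_j\},\Lambda_j(\Gamma_{i-1}))$-term. Put
  $m'=\mu(2n,\theta,r-1)$. Since $\ell_0\ge m$ and $\ell_0\ge m'$, two
  applications of Lemma~\ref{l:basic}\ref{i:upper} give
  \begin{align*}
    T_{\ell_{d+1+i}}(x)&\subseteq T_{\ell_{d+i}}(t^1)
      \subseteq T_{m'}(t^1),\\
    T_{\ell_i}(x)&\subseteq T_{\ell_{i-1}}(t^2)\subseteq T_{m'}(t^2).
  \end{align*}
  By the induction hypothesis on $r$, applied to $\Cl G^2$, the constant
  $(\kappa_x,T_{m'}(t^1),T_{m'}(t^2))$ is
  $(B\setminus\{b_j\},\Lambda_j(\Gamma_{i-1}))$-attainable. Thus the
  configuration in \eqref{eq:claim} belongs to
  $\Phi(\Gamma_{i-1})=\Gamma_i$, as claimed.

  Taking $i=d$ and $x=y$ in \eqref{eq:claim} and applying
  Proposition~\ref{p:power} to $\Gamma_d$, we conclude that
  $(\kappa_y,T_{\ell_d}(y))$ is attainable.
\end{proof}

We can now show that, as far as intersections with regular languages are
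concerned, the closures $K^{[M]}$ stabilize at a computable stage.

\begin{Thm}
  \label{t:main}
  From a recognizer $H$, one can compute an integer $M_0$ with the
  following property. If $L,K_1,\ldots,K_q$ are languages recognized by
  $H$ and the intersection
  \[
    L\cap K_1^{[M]}\cap\cdots\cap K_q^{[M]}
  \]
  is nonempty for $M=M_0$, then it is nonempty for every $M\ge1$.
\end{Thm}

\begin{proof}
  Let $n=|H|$, let $\Theta$ be the set of sorts of $\Cl G_H$, and put
  $m=\mu(n,|\Theta|,|\Theta|)$ and $M_0=nm$. Suppose that a forest $s$
  lies in the intersection for~$M_0$, and identify it with its encoding.
  By Lemma~\ref{l:basic}\ref{i:exact}, there is a set $X$ of at most
  $M_0$ nodes with $\val(s,X)\subseteq T_m(s)$. For each $i$, some piece
  of $s$ containing $X$ belongs to~$K_i$. By \eqref{eq:pieces}, the set
  $T_m(s)$ therefore meets $\alpha(K_i)$.

  Given $M$, Proposition~\ref{p:pumping} with $B=\Theta$ and
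  $\Lambda=\Lambda_H$ provides a nonempty forest $s'$ with
  $\alpha(s')=\alpha(s)$ and $T_m(s)\subseteq T_M(s')$. The equality
  gives $s'\in L$. The inclusion shows that $T_M(s')$ meets every
  $\alpha(K_i)$, so that $s'\in K_i^{[M]}$ by~\eqref{eq:pieces}.
\end{proof}

The first consequence is the solution of the separation problem and of
its extension to several languages, known as covering.

\begin{Cor}
  \label{c:separation}
  Given regular languages $L$ and $K$, it is decidable whether some
  member of $\Sigma_2$ separates $L$ from $K$, and a separating sentence
  can be computed when there is one. More generally, given regular
  languages $L,K_1,\ldots,K_q$, it is decidable whether $L$ is covered by
  finitely many members of $\Sigma_2$, each disjoint from some~$K_i$. The
  same holds for $\Sigma_2(<)$ if $K$ and the $K_i$ are commutative.
\end{Cor}

\begin{proof}
  Suppose that there is such a cover. Adding dummy variables, we may
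  assume that all its sentences have $M$ existential quantifiers. By
  Proposition~\ref{p:closure}, each member of the cover is disjoint from
  some $K_i^{[M]}$, so $L\cap\bigcap_iK_i^{[M]}$ is empty. Conversely, if
  this intersection is empty, then the complements of the $K_i^{[M]}$
  form a suitable cover. By Theorem~\ref{t:main}, it suffices to examine
  $M=M_0$. The intersection is then an effectively given regular
  language, which can be tested for emptiness. Separation is the case
  $q=1$.
\end{proof}

The problem raised in \cite{BS} is now settled.

\begin{Cor}
  \label{c:membership}
  It is decidable whether a regular language of finite forests belongs to
  $\Sigma_2$, and whether it belongs to $\Sigma_2(<)$. If it does, the
  least $M\ge1$ for which $M$ existential quantifiers suffice is
  computable.
\end{Cor}

\begin{proof}
  Apply Corollary~\ref{c:separation} to the language $L$ and its
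  complement~$K$. For $\Sigma_2(<)$, first check that $L$ is commutative,
  which amounts to the commutativity of $+$ in its syntactic forest
  algebra. The least number of quantifiers is the least $M$ such that
  $L\cap K^{[M]}=\emptyset$, by Proposition~\ref{p:closure}.
\end{proof}

Separation also yields definability in $\Sigma_2$ relative to any regular
class $C$, such as the class of trees over a ranked alphabet: one
separates $L\cap C$ from $C\setminus L$.

Boja\'nczyk and Segoufin also asked about richer signatures. We conclude
with the one that includes the ternary relation ``$z$ is the closest
common ancestor of $x$ and $y$'', where a node counts as an ancestor of
itself. We use the following special case of the decidability of cost
monadic logic over finite trees \cite{CL}. Given a monadic second-order
formula $\psi(X)$ and a regular language $L$, it is decidable whether
there is an integer $M$ such that every $s\in L$ has a set $X$ of at most
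$M$ nodes satisfying~$\psi$. The passage from forests to ranked trees is
provided by the usual binary encoding.

\begin{Cor}
  \label{c:cca}
  Separation and definability by $\exists^*\forall^*$ sentences remain
  decidable when the closest common ancestor relation is added to $<$
  and~$\lex$.
\end{Cor}

\begin{proof}
  Call a piece of $s$ \emph{closed} if, whenever two of its nodes have a
  common ancestor in the piece, their closest common ancestor in $s$ also
  belongs to the piece. Closed pieces are substructures for the extended
  signature, and a closed piece of a closed piece is closed. Whether a
  tuple of nodes induces a closed piece is expressed by a quantifier-free
  formula. Moreover, both operations in the proof of Lemma~\ref{l:small}
  produce closed pieces. Therefore the proof of
  Proposition~\ref{p:closure} applies with closed pieces in place of
  pieces, and so does the criterion~\eqref{eq:separation}. That criterion
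  is decidable by the result just quoted, applied to the formula stating
  that no closed piece containing $X$ belongs to~$K$.
\end{proof}

We have made no attempt to optimize the bound $M_0$, and the exact
complexity of these problems remains to be determined. The method does
not cover the child and next-sibling relations, which are not preserved
by the deletion of nodes.

\end{document}
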